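\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cnstr}[dfn]{Construction}
\newtheorem{rec}[dfn]{Recollection}
\newtheorem{qst}[dfn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MZ}{\mathrm{M}\mathbb{Z}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\map}{map}
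\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cof}{cofib}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Galois reconstruction of the motivic stable stems of an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the completed motivic stable stems of a field, and its completed algebraic $K$-theory spectrum, are determined by its Galois theory. No assumption is made on cohomological dimension, roots of unity or orderings. At an odd prime the input is the Galois group with its cyclotomic character. At the prime $2$ we use the lift of this character to the pro-$2$ fundamental group of $\Z[1/2]$.

The main point is that Hilbert's Theorem 90 gives the sphere of every field a very short presentation over the cyclotomic tower. At $2$, the relations are copies of the $\R$-motivic sphere.
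\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Once it is completed at a prime, the motivic sphere spectrum appears to remember very little about its base field. Over $\C$ its homotopy groups encode the Adams--Novikov spectral sequence \cite{Pst,GIKR}. Over $\R$, Burklund, Hahn and Senger \cite{BHS} built the whole $2$-complete Artin--Tate category out of $C_2$-equivariant homotopy theory. They asked whether such a \emph{Galois reconstruction} exists over every field, with only the Galois group and its cyclotomic character as input \cite[Question 1.2]{BHS}. The first test of this idea is the homotopy of the unit.

\begin{qst}\label{qst}
Are the completed motivic stable stems of a field determined by its Galois theory?
\end{qst}

The closest earlier work is that of Bachmann, Burklund and Xu \cite{BBX}. They reconstruct the cellular category over fields of small cohomological dimension. From this they compute the stable stems of all fields containing $\mu_{\ell^\infty}$ and, by a harder argument, of a larger class of fields, though not of all. For motives with finite coefficients, Positselski \cite{Pos} describes the Artin--Tate category by filtered Galois modules, subject to Koszulity conjectures, and Schemeil and Sparks \cite{SS} have computed its Balmer spectrum. Carlsson \cite{Car} raised the corresponding question for the $K$-theory spectrum.

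In this paper we answer Question \ref{qst} for all fields, at every prime $\ell$ other than the characteristic. Write $\wh\Ss_k$ for the $(\ell,\eta)$-completed sphere over $k$.

\begin{dfn}
Let $G_k$ be the Galois group over $k$ of the maximal pro-$\ell$ extension of $k(\mu_\ell)$. For $\ell$ odd, put $\Pi=\Z_\ell^\times$. For $\ell=2$, let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(\Spec\Z[1/2])$. This is the free pro-$2$ product $\Z/2*\Z_2$, and its abelianization is $\Z_2^\times$. A choice of base points gives a homomorphism $G_k\to\Pi$.
\end{dfn}

\begin{thm}\label{thm:main}
Let $k$ and $k'$ be fields of characteristic different from $\ell$. For every continuous homomorphism $\phi\colon G_{k'}\to G_k$ over $\Pi$ there are maps of spectra
\[
\map_k(\Gm^{w},\wh\Ss_k)\to\map_{k'}(\Gm^{w},\wh\Ss_{k'})\quad(w\in\Z),
\qquad K(k)_\ell\to K(k')_\ell,
\]
which are equivalences if $\phi$ induces an isomorphism on $H^*(-,\mu_\ell^{\otimes *})$. In particular, the homomorphism $G_k\to\Pi$ determines the bigraded group $\pi_{*,*}\wh\Ss_k$ and the homotopy type of $K(k)_\ell$.
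\end{thm}

The proof also shows what these groups are made of. A \emph{cell} is the suspension spectrum of a layer of the cyclotomic tower over $\Z[1/\ell]$, tensored with a power of $\Gm$. A \emph{two-term object} is the cofiber of a map between completed sums of cells.

\begin{thm}\label{thm:pres}
Let $k$ be a field of characteristic different from $\ell$.
\begin{enumerate}
\item If $\ell=2$, there are a two-term object $M$ over $\Z[1/2]$, a sum $R$ of powers of $\Gm$ over $\R$, and for each $w$ a cofiber sequence
\[
\map_\R(\Gm^w,\wh R)\to\map_{\Z[1/2]}(\Gm^w,M)\to\map_k(\Gm^w,\wh\Ss_k).
\]
\item If $\ell$ is odd and the prime $p$ topologically generates $\Z_\ell^\times$, there is a two-term object $M$ over $\F_p$ with $\map_{\F_p}(\Gm^w,M)\simeq\map_k(\Gm^w,\wh\Ss_k)$ for all $w$.
\end{enumerate}
\end{thm}

For $k=\F_3$ and $\ell=2$ one can take $M=\wh\Ss$ and $R=\Gm^{-1}$. Part (1) is then a form of the arithmetic square for $\Z[1/2]$ \cite{DF,BO}, and in general it is an analog of that square for an arbitrary field. The difficult fields are those whose $2$-adic cyclotomic character has infinite image containing $-1$, such as $\Q(t_1,\dots,t_n)$.

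\begin{rmk}
These theorems fall short of a full answer to \cite[Question 1.2]{BHS}. We reconstruct the mapping spectra between spheres, but not the category which they form. We do not show that the maps of Theorem \ref{thm:main} are multiplicative, or functorial in $\phi$. At $2$ we use slightly more than the cyclotomic character.
\end{rmk}

Sections \ref{sec:tower}--\ref{sec:proof} treat the prime $2$. In Section \ref{sec:tower} we find the presentation. In Section \ref{sec:low} we carry it from $k$ to $k'$, which is possible because it involves only the first two Milnor--Witt stems. In Section \ref{sec:split} we split the $\R$-motivic sphere off the sphere of the real cyclotomic tower. Section \ref{sec:proof} combines these steps, and Section \ref{sec:odd} treats odd primes.

\subsection*{Notations and conventions}

All motivic spectra are localized at $\ell$, and a subscript $\ell$ denotes completion. Put $S=\Spec\Z[1/\ell]$, and let $H$ be mod $\ell$ motivic cohomology. We write $\wh Y=\Tot(Y\otimes H^{\otimes\bullet+1})$ and call $Y$ \emph{complete} if $Y\simeq\wh Y$. Over $S$ or a field, if $Y$ is connective in the homotopy $t$-structure, then $\wh Y$ is its $(\ell,\eta)$-completion \cite[\S2]{BO}. It is therefore complete and has the same $H$-homology as $Y$.

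For $r\ge0$, let $S_r=S[\zeta+\zeta^{-1}]$ with $\zeta=\zeta_{2^{r+2}}$ if $\ell=2$, and $S_r=S[\zeta_{\ell^{r+1}}]$ if $\ell$ is odd. Let $S_\infty$ be the limit, $\Lambda$ its Galois group over $S$, and $\Lambda_r\cong\Z_\ell$ its Galois group over $S_r$. For a field $k$, let $k_r$ be the algebra of functions on $\Spec k\times_SS_r$.

The cells are $C_{r,n}=\Sigma^\infty_+S_r\otimes\Gm^{-n}$. The groups
\[\pi_d(Y)_n(r)=[\Sigma^dC_{r,n},Y]\]
carry restrictions, transfers and an action of $\Lambda$. We call $d$ the \emph{degree}, and say from now on that $Y$ is \emph{connective} if these groups vanish for $d<0$. Put $h(Y)=\pi_0(Y\otimes H)$. The \emph{infinite cell} $C_{\infty,n}=\colim_rC_{r,n}$ is the pushforward of $\Gm^{-n}$ from $S_\infty$. With limits along transfers, there is an exact sequence
\begin{equation}\label{eq:milnor}
0\to{\lim_r}^1\pi_1(Y)_n(r)\to[C_{\infty,n},Y]\to\lim_r\pi_0(Y)_n(r)\to0.
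\end{equation}

Let $\A\subset\SH(S)$ be the localizing subcategory generated by the cells. The right adjoint of its inclusion is $\A$-linear and preserves limits and colimits, and we apply it tacitly. Let $A_k\in\A$ be the pushforward of $\wh\Ss_k$. It is complete, and $\pi_*(A_k)_*(r)$ consists of the completed stable stems of $k_r$.

\begin{rec}\label{rec:mot}
We use the following results of Spitzweck \cite{Spi18,Spi20} over $S$. There is an equivalence $\MGL/(x_1,x_2,\dots)\simeq\MZ$. The slice $s_j\MGL$ is a finite sum of copies of $\Sigma^{2j,j}\MZ$, and $f_j\MGL$ is a colimit of spectra $\Sigma^{2i,i}\MGL$ with $i\ge j$. The spectrum $H\otimes H$ is the sum of $H$ and of spectra $\Sigma^d\Gm^n\otimes H$ with $d\ge1$.

Let $X$ be the spectrum of a field or of a ring of $\ell$-integers. By \cite{Voe03,Voe11,Gei}, the map $H^{p,q}(X)\to H^p_\et(X,\mu_\ell^{\otimes q})$ is bijective for $p\le q$ and injective for $p=q+1$. Its source vanishes for $p>q+\dim X$, for $q<0$, and for $q=0\ne p$.
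\end{rec}

\begin{rec}\label{rec:et}
Bachmann's rigidity theorem \cite{Bac} gives a symmetric monoidal left adjoint $Y\mapsto Y^\et$ from $\SH(S)$ to $\ell$-complete hypersheaves of spectra on $S_\et$, and similarly over prime fields. Call a sheaf \emph{finite} if it has finitely many nonzero homotopy sheaves, all finite and locally constant. If $Y^\et/\ell$ is finite, there is a natural map
\[\map_X(\Ss,Y)_\ell\to\lim_N R\Gamma_\et(X,Y^\et/\ell^N),\]
defined by continuity for every affine $S$-scheme $X$.

The Kummer maps $\Gm\to\{B\mu_{\ell^i}\}_i$ and $\PP^\infty\to\{B^2\mu_{\ell^i}\}_i$ are pro-isomorphisms on the mod $\ell$ homology of stalks. Hence they are pro-equivalences on every truncation of the mod $\ell^N$ suspension spectra. Say that a diagram of sheaves \emph{descends} if it is pulled back from the topos of continuous $\Z_\ell^\times$-sets. Then the realizations of $\Gm$, of $\PP^1\to\PP^\infty$, and of the multiplication on $\PP^\infty$ descend.
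\end{rec}

\section{The cyclotomic tower}\label{sec:tower}

In this section $\ell=2$. Our goal is the following presentation of $A_k$. As usual, $\rho\in H^{1,1}$ and $\tau\in H^{0,1}$ are the classes of $-1$.

\begin{prop}\label{prop:pres}
There are a two-term object $M$, a map $g\colon M\to A_k$, and maps $z_\alpha\colon C_{\infty,n_\alpha}\to M$ with $gz_\alpha\simeq0$, such that $\pi_*(M\otimes H)=h(M)[\tau]$ and
\[0\to\bigoplus_\alpha\F_2[\rho]\,\bar z_\alpha\to h(M)(0)\xrightarrow{g}H^*(k,\F_2)\to0\]
is exact. Here $\bar z_\alpha$ is the class of the restriction of $z_\alpha$ to $C_{0,n_\alpha}$.
\end{prop}

The proof studies Milnor $K$-theory modulo transfers in the tower. Kahn \cite{Kah} used cyclotomic transfers in a similar way. Lemma \ref{lem:h90} below is a relative of the theorems of Lemire, Min\'a\v{c}, Schultz and Swallow \cite{LMSS} on the Galois module structure of Galois cohomology.

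\begin{lem}\label{lem:adams}
Let $Y\in\A$ be complete, with $Y\otimes H$ connective.
\begin{enumerate}
\item $Y$ is connective, and $\pi_0(Y)/(2,\eta)\cong h(Y)$.
\item If the transfers in $h(Y)$ are surjective, then every element of $h(Y)_n(r)$ is the restriction of a map $C_{\infty,n}\to Y$.
\item Let $u\colon\pi_0(Y)_*(r)\to U_*$ be a map of graded $\Z[\eta]$-modules, where each $U_n$ is derived $2$-complete and $\bigcap_N\eta^NU=0$. If $\ker u$ surjects onto $h(Y)(r)$, then $u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The layers of the Adams tower of $Y$ are sums of spectra $\Sigma^d\Gm^n\otimes Y\otimes H$ with $d\ge0$, so $Y$ is connective. By Recollection \ref{rec:mot}, $H$ is obtained from $\Ss$ by killing $2$ and $\eta$ and then attaching cells of degree at least $2$. This proves (1).

For (2), extend the element to a sequence compatible under transfers, and use \eqref{eq:milnor} to obtain a map to $Y\otimes H$. The obstructions to lifting it through the Adams tower lie in $\lim^1$ of sums of shifts of $h(Y)$, and these groups vanish.

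For (3), the image $U'$ of $u$ is derived $2$-complete in each grading, and $U'=2U'+\eta U'$. So $U'/\eta U'$ is derived complete and $2$-divisible, hence zero. Thus $U'\subset\bigcap_N\eta^NU=0$.
\end{proof}

Let $\epsilon_r$ be the generator of $H^1(\Lambda_r,\F_2)$, regarded as a class in $H^{1,1}(S_r)$. It is $\Lambda$-invariant, and $\tr\epsilon_{r+1}=\epsilon_r$.

\begin{dfn}
A complete object $Y\in\A$ is \emph{Milnor} if $\pi_*(Y\otimes H)=h(Y)[\tau]$ and, for $h=h(Y)$ and every $r$, the complex
\[\cdots\to h_n(r)\xrightarrow{\res}h_n(r+1)\xrightarrow{\tr}h_n(r)\xrightarrow{\epsilon_r}h_{n+1}(r)\xrightarrow{\res}\cdots\]
is exact. In that case put $\Psi_r(Y)=h(r)/\tr h(r+1)\cong\epsilon_r\,h(r)$.
\end{dfn}

The object $A_k$ is Milnor, by the long exact sequence of a double cover. An extension of Milnor objects is Milnor, because the boundary map on $H$-homology is $\tau$-linear and vanishes in degree $0$. So is the fiber of a map of Milnor objects which is surjective on $h$. In both cases $h$ gives a short exact sequence.

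\begin{lem}\label{lem:base}
The ring $H^*_\et(S_r,\F_2)$ is generated by units, and $H^{*,*}(S_r)=H^*_\et(S_r,\F_2)[\tau]$. Restriction to the real places is bijective on $H^n_\et$ for $n\ge2$, and is surjective on $H^1_\et$ with kernel spanned by $\epsilon_r$.
\end{lem}

\begin{proof}
The fraction field of $S_r$ is totally real, has one prime above $2$, and has odd narrow class number by Weber's theorem. So $H^1_\et$ is the group of units modulo squares, it has rank $2^r+1$, and all signatures occur. The class $\epsilon_r$ is nonzero and totally positive. The claim for $n\ge2$ is the computation of the Brauer group together with Tate's theorem \cite[Chapter VIII]{NSW}. Generation by units follows. Finally, for $q\ge1$ the group $H^{q+1,q}(S_r)$ injects into $H^{q+1}_\et$ and dies at the real places, so it is zero.
\end{proof}

Consequently, completed sums of finite or infinite cells are Milnor. Moreover,
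\begin{equation}\label{eq:psi}
\Psi_r(\wh C_{s,n})=\F_2[\Lambda/\Lambda_s]\ \text{ for } s\le r,\qquad\Psi_r(\wh C_{s,n})=0\ \text{ for } r<s\le\infty,
\end{equation}
where the first module is spanned by the conjugates of the tautological class. Let $\Omega$ be the profinite set of real places of $S_\infty$. The map $H^*_\et(S_\infty,\F_2)\to C(\Omega,\F_2)[\rho]$ is injective, and is bijective in positive degrees.

\begin{lem}\label{lem:h90}
Let $\sigma$ generate $\Lambda_r/\Lambda_{r+1}$. Restriction identifies $\Psi_r(A_k)$ with the homology of $1+\sigma$ on $\Psi_{r+1}(A_k)$.
\end{lem}

\begin{proof}
The map is well defined because $\res\tr=1+\sigma$. Suppose that $\res x-(1+\sigma)y$ is a transfer. Then $\epsilon_{r+1}\res(x-\tr y)=0$. Applying $\tr$ gives $\epsilon_rx=0$, so $x$ is a transfer. This proves injectivity.

For surjectivity, let $y\in H^n(k_{r+1},\F_2)$ be such that $(1+\sigma)y$ is a transfer. Then $\tr(\epsilon_{r+1}y)$ restricts to zero, so it equals $\epsilon_rx$ for some $x$. Lift $x$ and $y$ to classes $\tilde x$ and $\tilde y$ in Milnor $K$-theory. Let $\chi\colon\Lambda_r\to\Q_2/\Z_2$ be a character of order $4$, so that $2\chi=\epsilon_r$ and $\res\chi=\epsilon_{r+1}$. By the projection formula,
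\[\chi\cup(\tr\tilde y-2\tilde x)=0\quad\text{in } H^{n+1}(k_r,\Q_2/\Z_2(n)).\]
Tensor the exact sequence $0\to\Z\to\Z[C_4]\to\Z[C_4]\to\Z\to0$, which represents the Bockstein of $\chi$, with the \'etale motivic complex $\Z_{(2)}(n)$. Hilbert's Theorem 90 says that $H^{n+1}_\et(k_{r+2},\Z_{(2)}(n))=0$ \cite{Voe03}. It follows that a class in $K^M_n(k_r)_{(2)}$ killed by $\chi$ is a norm from $k_{r+2}$. Reducing mod $2$, we find $v$ with $\tr(y-\tr v)=0$. Thus $y-\tr v$ is a restriction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pres}]
\emph{Finite cells.} We choose sets $B_s\subset H^*(k_s,\F_2)$ of homogeneous elements such that, for every $r$,
\[U_r:=\bigoplus_{s\le r}\F_2[\Lambda/\Lambda_s]\{B_s\}\to\Psi_r(A_k)\]
is an isomorphism. Let $B_0$ lift a basis of $\Psi_0(A_k)$, and suppose $B_0,\dots,B_r$ are given. Since $\sigma$ acts trivially on $U_r$, Lemma \ref{lem:h90} shows that $U_r\to\Psi_{r+1}(A_k)$ is injective and that its cokernel is free over $\F_2[\langle\sigma\rangle]$. A module over a cyclic $2$-group which is free over the subgroup of order $2$ is free. Let $B_{r+1}$ lift a basis of this cokernel.

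Lifting the elements of the $B_s$ to $\pi_0A_k$, we obtain a sum of cells $P$ and a map $\wh P\to A_k$. By \eqref{eq:psi}, it is an isomorphism on every $\Psi_r$.

\emph{Infinite cells.} Let $Y$ be the cofiber of this map. Then $h(Y)$ is the cokernel of $h(P)\to h(A_k)$, so its transfers are surjective. By Lemma \ref{lem:adams}(2) there are a sum $D$ of infinite cells $C_{\infty,n}$ with $n\ge0$ and a map $\wh D\to Y$ which is surjective on $h$. Put $M=A_k\times_Y\wh D$, and let $g$ be the projection. As an extension of $\wh D$ by $\wh P$, the object $M$ is Milnor, and $g$ is surjective on $h$. The map $\Psi_r(\wh P)\to\Psi_r(M)$ is surjective, so $g$ is an isomorphism on every $\Psi_r$.

Write $D$ as the cofiber of a self-map of a sum $D'$ of finite cells. Since $\wh P$ is connective, $D'\to\wh D$ lifts to $M$. The resulting map $\wh P\oplus\wh D'\to M$ has fiber $\wh D'$. Hence $M$ is a two-term object.

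\emph{Relations.} The fiber $Z$ of $g$ is Milnor. If $x\in h(Z)(r)$, then its class in $\Psi_r(M)\cong\Psi_r(A_k)$ vanishes, so $\epsilon_rx=0$. Therefore the transfers of $h(Z)$ are surjective and its restrictions are injective. In particular $h(Z)(0)$ embeds in $\colim_rh(M)(r)$. The latter has no $\rho$-torsion, since $H^*_\et(S_\infty,\F_2)$ has none. So the nonnegatively graded $\F_2[\rho]$-module $h(Z)(0)$ is free. Lemma \ref{lem:adams}(2) realizes a basis by maps $C_{\infty,n_\alpha}\to Z$, and we let $z_\alpha$ be their composites to $M$.
\end{proof}

\section{The first two Milnor--Witt stems}\label{sec:low}

In this section $\ell=2$, and $\phi\colon G_{k'}\to G_k$ is a homomorphism over $\Pi$. We show that the presentation of the previous section can be moved along $\phi$.

\begin{prop}\label{prop:transport}
Let $M$ be a two-term object and $g\colon M\to A_k$ a map. There is a map $g'\colon M\to A_{k'}$ with $h(g')=\phi^*h(g)$, such that $gz\simeq0$ implies $g'z\simeq0$ for every $z\colon C_{\infty,n}\to M$.
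\end{prop}

We compare both fields with a truncated \'etale sphere. The truncation is chosen so that the comparison is bijective on $\pi_1$, whatever the cohomological dimension.

\begin{cnstr}
The cohomology of a finite $2$-primary $\Pi$-module agrees with its \'etale cohomology over $S$ \cite{DF}, \cite[Chapter X]{NSW}. Hence, for compact $Z\in\A$, the finite sheaf $(Z^\vee)^\et\otimes(\tau_{\le3}\Ss)/2^N$ comes functorially from $\Pi$. Let $T_k\in\A$ represent
\[Z\mapsto\lim_NR\Gamma\big(G_k,(Z^\vee)^\et\otimes(\tau_{\le3}\Ss)/2^N\big).\]
By the norm residue theorem, this is also the \'etale cohomology of $k$. The object $T_k$ is $2$-complete and $\eta^4$ acts on it by zero. So realization gives a map $e\colon A_k\to T_k$, which is multiplicative on homotopy groups. The homomorphism $\phi$ induces a map $\phi^*\colon T_k\to T_{k'}$ in $\A$.
\end{cnstr}

\begin{rec}\label{rec:slices}
We need the following facts about the slice spectral sequence of a field of characteristic not $2$ \cite{RSO}. The slice completion of $\Ss$ is its $\eta$-completion, and
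\[s_q\Ss=\bigoplus_s\Sigma^{2q-s,q}\,\mathrm{M}\Ext^{s,2q}_{\mathrm{BP}_*\mathrm{BP}}(\mathrm{BP}_*,\mathrm{BP}_*).\]
The summands with $q-s\le1$ are $\MZ$, the copies of $H$ on $\alpha_1^q$, and $\Sigma^{3,2}\MZ/4$. The only other summand with $q\le3$ is the copy of $\Sigma^{5,3}H$ on $\alpha_3$. For $q\ge4$, the component of $d_1$ from $\alpha_3\alpha_1^{q-4}$ to $\alpha_1^q$ is $\tau$.

By \cite{Mor,OVV,Lev}, the slice filtration on $\pi_0(\Ss)_n=K^M_n\times_{K^M_n/2}I^n$ is given by the powers $I^{n+q}$, $q\ge1$, of the fundamental ideal of the Witt ring, and no differential enters degree $0$. Writing $\wh I^n=\lim_NI^n/I^N$, we obtain
\begin{equation}\label{eq:pi0}
\pi_0(\wh\Ss_k)_n=H^n(k,\Z_2(n))\times_{H^n(k,\F_2)}\wh I^n.
\end{equation}
\end{rec}

\begin{lem}\label{lem:pi1}
The map $e$ is bijective on $\pi_1$, and its kernel on $\pi_0(-)_n$ is $\wh I^{n+4}$.
\end{lem}

\begin{proof}
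Let $Y$ be the quotient of $\Ss/f_4\Ss$ by the summand $\Sigma^{5,3}H$ of $s_3\Ss$, and let $Y'$ be the fiber of $\Ss\to Y$. In the slice spectral sequence of $Y'$, degree $1$ consists of the classes $\tau x\,\alpha_1^q$ with $q\ge4$ and $x\in K^M_*/2$. Each is hit by $d_1(x\,\alpha_3\alpha_1^{q-4})$. No later differential leaves degree $2$, so there is no $\lim^1$ term and $\pi_1\wh{Y'}=0$. Also, $\pi_0(\wh{Y'})_n=\wh I^{n+4}$ injects into $\pi_0(\wh\Ss)_n$. Thus $\pi_1\wh\Ss\cong\pi_1\wh Y$.

All five layers of $Y$ have $q-s\le1$. By Recollection \ref{rec:mot}, the map from $\wh Y$ to cohomology with coefficients in $Y^\et$ therefore has cofiber in degrees $\le0$. So it is bijective on $\pi_1$ and injective on $\pi_0$.

It remains to identify $Y^\et$. It is $3$-truncated, with $\pi_0=\Z_2$ and with $\pi_1,\pi_2,\pi_3$ of orders $2,2,8$. Over an algebraically closed field, what we have just proved shows that $\Ss^\et\to Y^\et$ is surjective on the last three groups. Comparing orders gives $Y^\et\simeq\tau_{\le3}\Ss_2$.
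\end{proof}

The next lemma refines the fact that the Witt ring is a Galois invariant \cite{MS}.

\begin{lem}\label{lem:theta}
There are ring maps $\theta\colon\pi_0(A_k)_*(r)\to\pi_0(A_{k'})_*(r)$ which lift $\phi^*$ and satisfy $e\theta=\phi^*e$. They commute with restrictions, transfers and $\Lambda$. They preserve $\eta$, and the symbol $[u]$ of every unit $u$ of $S_r$.
\end{lem}

\begin{proof}
The Witt ring of a field is the quotient of the group ring of $H^1(-,\F_2)$ by $1+\langle-1\rangle$ and by the elements $(1-\langle a\rangle)(1-\langle b\rangle)$ with $(a)(b)=0$. So $\phi$ acts on both factors of \eqref{eq:pi0}, and this defines $\theta$. It commutes with restrictions and $\Lambda$ and preserves $\eta$. It preserves $[u]$ because the Kummer class of $u$ comes from $\Pi$.

By Lemma \ref{lem:adams}(3), it suffices to check $e\theta=\phi^*e$ on a symbol $[a]$. Choose units $a_i\in k'_r$ whose Kummer classes agree mod $2^i$ with the image under $\phi^*$ of that of $a$. By \eqref{eq:pi0}, $[a_i]$ converges $2$-adically to $\theta[a]$. By Recollection \ref{rec:et}, $e[a]$ mod $2^N$ is a natural function of the Kummer class of $a$ mod $2^i$, for $i\gg N$. Hence $e[a_i]$ converges to $\phi^*e[a]$. The group $\pi_0(T_{k'})_1(r)$ is derived complete, and it has bounded torsion because $H^1(k'_r,\Z_2(1))$ does. It is therefore separated, so the two limits agree.

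For transfers, only the Witt factor is in question. By additivity and continuity, it is enough to treat a form $\langle b\rangle$ over $k_{r+1}$. The motivic transfer is the trace form \cite{Hoy}, so $\theta\tr\langle b\rangle$ and $\tr\theta\langle b\rangle$ are classes of binary forms. They have the same image under $e$, so they agree mod $I^4$ by Lemma \ref{lem:pi1}. A binary form is determined by its discriminant and Clifford invariant, so they are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
Write $M=\cof(\wh P_1\to\wh P_0)$. Define $g'$ on each cell of $P_0$ by applying $\theta$ to $g$. On $\pi_0\wh P_0$, the maps $g'$ and $\theta g$ agree on everything obtained from the cells by restrictions, transfers, conjugations and multiplication by symbols of units of the $S_r$. These elements span $h(P_0)$ by Lemma \ref{lem:base}. Hence $g'=\theta g$ on $\pi_0\wh P_0$, by Lemma \ref{lem:adams}(3) and \eqref{eq:pi0}.

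In particular $g'$ is null on $P_1$, so it extends to $M$. Since $\pi_0\wh P_0$ surjects onto $\pi_0M$, every extension satisfies $g'=\theta g$ on $\pi_0M$, and thus $h(g')=\phi^*h(g)$. The maps $eg'$ and $\phi^*eg$ agree on $P_0$, so they differ by an element of $[\Sigma P_1,T_{k'}]$. This group equals $[\Sigma P_1,A_{k'}]$ by Lemma \ref{lem:pi1}. We may therefore choose the extension so that $eg'\simeq\phi^*eg$.

Now suppose $gz\simeq0$. Then $g'z$ vanishes on every $C_{r,n}$, so it lies in the $\lim^1$ term of \eqref{eq:milnor}. By Lemma \ref{lem:pi1}, $e$ is injective on that term, and $eg'z\simeq\phi^*egz\simeq0$.
\end{proof}

\section{Splitting off the real sphere}\label{sec:split}

Each relation in Proposition \ref{prop:pres} generates a copy of $\F_2[\rho]$, but the cell which carries it has much larger homology. In this section we cut that cell down to the size of $\R$. The two ideas involved, descent of \'etale cobordism to $\Z_\ell^\times$ and lifting by connectivity, come from \cite{BBX}. Real places require a further step.

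We begin, for any $\ell$, with a substitute for $\MGL$ whose descent is evident. Its topological version was studied by Baker and Richter \cite{BR}.

\begin{cnstr}\label{cnstr:J}
Let $J$ be the free associative algebra on the pointed object $\Ss\to\Sigma^{-2,-1}\Sigma^\infty\PP^\infty$ of $\SH(S)$. It has a tautological orientation $x$, so it satisfies the projective bundle formula. For a vector bundle $V$, the monic polynomial relation for $x$ on $\PP(V)$ defines a Thom class on $\PP(V\oplus1)/\PP(V)$. Adding a trivial line multiplies this polynomial on the right by $x$, and suspends the class. None of this uses commutativity, so we obtain a unital map $\MGL\to J$. Hence each $J^{\otimes m}$ is a retract of $J^{\otimes m}\otimes\MGL$, which is a sum of spectra $\Sigma^{2i,i}\MGL$, finitely many for each $i\ge0$.

From now on, $E=(E^j)_{j\ge0}$ denotes either the cosimplicial tower $f_j(J^{\otimes\bullet+1})$ or the tower $f_j\mathrm{KGL}=\Sigma^{2j,j}\kgl$. In both cases $E^j/E^{j+1}$ is a finite sum of copies of $\Sigma^{2j,j}\MZ$, and $E^j$ is built from spheres $\Ss^{2i,i}$ with $i\ge j$. For $Y\in\SH(X)$, put
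\[\Gamma_X(Y;E^j)=\lim_i\map_X(\Ss,Y\otimes E^j/E^i)_\ell.\]
These towers are complete, so equivalences between them are detected on layers mod $\ell$.
\end{cnstr}

\begin{lem}\label{lem:tower}\
\begin{enumerate}
\item The diagram of finite sheaves $(E^j/E^i)^\et/\ell^N$ descends.
\item If the spectra $\map_X(\Gm^n,Y\otimes H)$ are bounded below uniformly in $n$, then $\Tot\Gamma_X(Y;J^{\otimes\bullet+1})\simeq\map_X(\Ss,\wh Y)$.
\item $\Gamma_S(A_k;\kgl)\simeq K(k)_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $J^\et$ descends by Recollection \ref{rec:et}. So does $\mathrm{KGL}^\et$, since $\mathrm{KGL}=\Sigma^\infty_+\PP^\infty[\beta^{-1}]$ \cite{GS}. The sheaves in (1) are obtained from $(J^\et)^{\otimes\bullet+1}/\ell^N$ or $\mathrm{KGL}^\et/\ell^N$ by truncating to degrees $[2j,2i)$.

For (2), the layers mod $\ell$ are $H$-modules, so $\Gamma_X(Y;E^0)\simeq\Tot\Gamma_X(Y\otimes H^{\otimes\bullet+1};E^0)$. For $Y'=Y\otimes H^{\otimes m}$, the limit over $i$ converges to $\map_X(\Ss,Y'\otimes E^0)$ by connectivity. Since $Y'$ is a $J$-module, its $J$-resolution is split. Now exchange the two totalizations. Part (3) is the convergence of the slice tower of $\kgl$ over a field.
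\end{proof}

We will use the following observation. Let $U$ and $V$ be diagrams of spectra, and suppose that $\Omega^\infty\map(U_a,V_b)$ is contractible whenever there is an arrow $a\to b$. Then the space of maps $U\to V$, which is a limit of such spaces, is contractible.

\begin{prop}\label{prop:split}
Let $\ell=2$. For each $n\in\Z$ there is a map of towers, cosimplicial when $E$ is,
\[s\colon\Gamma_\R(\Gm^{-n};E)\to\Gamma_{S_\infty}(\Gm^{-n};E)=\Gamma_S(C_{\infty,n};E).\]
On layers mod $2$, it is given by the ring map $\F_2[\rho,\tau]\to H^{*,*}(S_\infty)$.
\end{prop}

\begin{proof}
Motivic cohomology vanishes in negative weights, so we need only consider $j\ge n$. Put $m=j-n\ge0$ and $\Gamma^m(X)=\Gamma_X(\Ss^{-2n,-n};E^j)$. The layers of $\Gamma^m(X)$ are sums of the complexes $\Z_2(q)[2q]$ with $q\ge m$.

\emph{Step 1.} Let $S'=S_\infty[\sqrt{-1}]$. By Lemma \ref{lem:base}, multiplication by $\rho$ on $H^*_\et(S_\infty,\F_2)$ is injective, and is surjective onto degrees $\ge2$. So $H^{\ge2}_\et(S',\F_2)=0$, and the motivic and \'etale cohomology of $S'$ agree in positive weights. The map from $\Gamma^m(S')$ to its \'etale counterpart therefore has cofiber in negative degrees.

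By Lemma \ref{lem:tower}(1), the realization of $E$ over $S_\infty$ is pulled back from $C_2=\{\pm1\}$. Inflation thus gives a $C_2$-equivariant map from $\Gamma^m(\C)$ to the \'etale counterpart of $\Gamma^m(S')$. Since $\Gamma^m(\C)$ is connective, it lifts uniquely to an equivariant map of diagrams $\Gamma^m(\C)\to\Gamma^m(S')$.

\emph{Step 2.} Put
\begin{align*}
\Phi^m(X)&=\cof\big(\Gamma^m(X[\sqrt{-1}])_{hC_2}\to\Gamma^m(X)\big),\\
N^m(X)&=\cof\big(\Gamma^m(X)\to\Gamma^m(X[\sqrt{-1}])^{hC_2}\big).
\end{align*}
We want to lift $\Gamma^m(\R)\to\Gamma^m(S')^{hC_2}$ to $\Gamma^m(S_\infty)$. The obstruction factors through a map of diagrams $\Phi^m(\R)\to N^m(S_\infty)$. We show that $\Phi^m(\R)$ is $m$-connective and that $N^m(S_\infty)$ lies in degrees $<m$. Arrows of the diagram do not increase $m$, so the obstruction then vanishes.

Over $\R$, the $2$-complete sections of an effective cellular spectrum are the fixed points of its Betti realization \cite[\S\S3--4]{BHS}. The layers become $\Sigma^{q(1+\sigma)}\underline\Z_2$, with $\sigma$ the sign representation. These contribute to $\Phi$ in degrees $\ge q$ and to $N$ in degrees $\le q-2$. Hence $\Phi^m(\R)$ is $m$-connective. The realization of $J^{\otimes\bullet+1}$ is cofree, by Construction \ref{cnstr:J} and the cofreeness of $\mathrm{MU}_\R$ \cite{HK}. So $\Sigma N^m(\R)$ is built from the contributions of the finitely many $q<m$, and $N^m(\R)$ lies in degrees $\le m-4$. The same bound holds for $\mathrm{KGL}$, because the cofiber of $\mathrm{ko}\to\mathrm{ku}^{hC_2}$ lies in degrees $\le-4$.

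Over $S_\infty$, the mod $2$ layer of $N$ in weight $q\ge1$ is a sum of copies of $(\tau^{>q}R\Gamma_\et(S_\infty,\F_2))[2q]$. By Lemma \ref{lem:base}, for $1\le m\le i$, restriction to the real places gives
\[\pi_d\big((N^m/N^i)(S_\infty)/2\big)\cong C\big(\Omega,\pi_d((N^m/N^i)(\R)/2)\big).\]
The groups over $\R$ are finite, and their limit over $i$ vanishes for $d\ge m-2$. So in these degrees both towers are pro-zero. Hence $N^m(S_\infty)/2$, and with it $N^m(S_\infty)$, lies in degrees $\le m-3$. For $m=0$ there is one more layer, which lies in negative degrees. This completes the construction of $s$.

By construction, $s$ covers inflation from $C_2$ in \'etale cohomology. Since $H^{*,*}(S_\infty)$ injects into \'etale cohomology, this determines its effect on layers.
\end{proof}

\section{Galois reconstruction}\label{sec:proof}

In this section we prove Theorems \ref{thm:main} and \ref{thm:pres} for $\ell=2$. We treat $w=0$; for other $w$, tensor every object with $\Gm^{-w}$.

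Choose $M$, $g$ and $z_\alpha$ as in Proposition \ref{prop:pres}, and $g'\colon M\to A_{k'}$ as in Proposition \ref{prop:transport}. Let $R=\bigoplus_\alpha\Gm^{-n_\alpha}\in\SH(\R)$. Let $Q$ be the cofiber of the composite
\[\Gamma_\R(R;E)\xrightarrow{s}\Gamma_S\Big(\bigoplus_\alpha C_{\infty,n_\alpha};E\Big)\xrightarrow{z}\Gamma_S(M;E).\]
Both $gz$ and $g'z$ are null in $\SH(S)$. So $g$ and $g'$ induce maps of towers
\[\Gamma_S(A_k;E)\longleftarrow Q\longrightarrow\Gamma_S(A_{k'};E).\]

The classes $\rho$ and $\tau$ are defined over $S$. By Proposition \ref{prop:split}, the map $zs$ is therefore given on layers mod $2$ by
\[\bigoplus_\alpha\F_2[\rho,\tau]\,\bar z_\alpha\to h(M)(0)[\tau].\]
By Proposition \ref{prop:pres} this map is injective, and $g$ identifies its cokernel with $H^*(k,\F_2)[\tau]$. Hence $Q\to\Gamma_S(A_k;E)$ is an equivalence. Taking $E^0=J^{\otimes\bullet+1}$ and totalizing by Lemma \ref{lem:tower}(2) gives Theorem \ref{thm:pres}(1).

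We also obtain a map $\Gamma_S(A_k;E)\to\Gamma_S(A_{k'};E)$. Since $h(g')=\phi^*h(g)$, it is $\phi^*$ on layers mod $2$, so it is an equivalence whenever $\phi^*$ is an isomorphism. Parts (2) and (3) of Lemma \ref{lem:tower} now give Theorem \ref{thm:main}. \qed

\section{Odd primes}\label{sec:odd}

In this section $\ell$ is odd. There are no real places to account for, and $\pi_0(\wh\Ss_k)_n=H^n(k,\Z_\ell(n))$. On the other hand, Lemma \ref{lem:base} has no analog at irregular primes. We compensate by finding a presentation whose attaching map descends.

For a finite union of copies of the $S_r$, consider the graded ring with the locally constant integer-valued functions in grading $0$ and the $\ell$-power roots of unity in grading $1$. With their restrictions, norms and $\Lambda$-actions, these rings form a graded Mackey ring $\mathcal R$, over which $K^M_*(k_\bullet)$ is a module. Kummer theory gives
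\[\mathcal R(r)/\ell\cong H^*(\Lambda_r,\mu_\ell^{\otimes*})\cong K^M_*((\F_p)_r)/\ell,\]
where $p$ is as in Theorem \ref{thm:pres}. \emph{Free} modules are sums of representable ones. A map between free modules lifts to a map between sums of cells, each of whose components is a finite sum of maps $C_{r,n}\to C_{r',n'}$ with $n'\in\{n,n-1\}$, built from restrictions, transfers, conjugations and symbols of roots of unity. The realization of each such map descends.

\begin{prop}\label{prop:odd}
The $\mathcal R/\ell$-module $K^M_*(k_\bullet)/\ell$ has projective dimension at most $1$.
\end{prop}

\begin{proof}
Fix $n$, and put $V=K^M_n(k_\infty)/\ell$ and $D=H^n(k_\infty,\Q_\ell/\Z_\ell(n))$. By the norm residue theorem, $D[\ell]=V$ and $H^n(k_r,\Q_\ell/\Z_\ell(n))$ is divisible. The latter group surjects onto $D^{\Lambda_r}$, which is therefore divisible too. Its Tate module $L_r$ is torsion-free and complete, with $L_r/\ell=V^{\Lambda_r}$ and $L_r^{\Lambda_s}=L_s$ for $s\le r$. So reduction mod $\ell$ is surjective on the invariants of every subgroup of the cyclic group $\Lambda_0/\Lambda_r$. It follows that $H^1(-,L_r)$ vanishes on all these subgroups.

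Every finitely generated $\Z_\ell$-lattice over a cyclic $\ell$-group embeds in a permutation lattice with quotient a summand of a permutation lattice \cite{EM,TW}. By the vanishing of $H^1$, every map from such a lattice to $L_r$ factors through a permutation lattice. A finite $\Lambda_0$-submodule of $V$ lies in the reduction of a finitely generated saturated sublattice of some $L_r$. So its inclusion into $V$ factors through a permutation module.

Choose an exact sequence $0\to W_1\to W_0\to V\to0$ which is surjective on all $\Lambda_r$-invariants, with $W_0$ a sum of modules $\F_\ell[\Lambda/\Lambda_r]$. By the last paragraph, it is pure over $\F_\ell[[\Lambda_0]]\cong\F_\ell[[t]]$. Decompose it under $\mu_{\ell-1}\subset\Lambda$. By Kulikov's theorem, a submodule of a direct sum of cyclic modules is again one, so each eigenspace of $W_1$ is a sum of finite cyclic modules. Each of these is pure in $W_0$, hence a summand of it, hence of dimension a power of $\ell$. Thus $W_1$ is a summand of a permutation $\Lambda$-module.

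Discrete $\F_\ell[\Lambda]$-modules have global dimension $1$, so $R\Gamma_\et(k_\infty,\F_\ell)$ is the sum of its cohomology modules. Therefore $K^M_*(k_\bullet)/\ell$ is the sum over $n$ of shifts of $H^*(\Lambda_\bullet,V\otimes\mu_\ell^{\otimes*})$. Applying $H^*(\Lambda_\bullet,-\otimes\mu_\ell^{\otimes*})$ to the sequence above gives a short exact sequence, which is the required resolution.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:pres} for $\ell$ odd]
Choose a surjection $\mathcal P_0\to K^M_*(k_\bullet)$ from a free $\mathcal R$-module. The kernel of its reduction mod $\ell$ is projective. After adding to $\mathcal P_0$ a large free module which maps to zero, this kernel is free. Lifting a basis gives a complex $\mathcal P_1\to\mathcal P_0\to K^M_*(k_\bullet)$ which is short exact mod $\ell$. Lift the first map to a map $P_1\to P_0$ of sums of cells as above, with cofiber $M'$. The $\mathcal R$-linear maps
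\[K^M_*(k_\bullet)\to H^*(k_\bullet,\Z_\ell(*))\xrightarrow{\phi^*}H^*(k'_\bullet,\Z_\ell(*))\]
give maps $g\colon M'\to A_k$ and $g'\colon M'\to A_{k'}$.

Next we construct $s\colon\Gamma_{\F_p}(M';E)\to\Gamma_S(M';E)$. The absolute Galois group of $\F_p$ surjects onto $\Lambda$, with kernel of order prime to $\ell$. So for a cell $C=C_{r,n}$, inflation maps $\Gamma_{\F_p}(C;E)$ to the \'etale counterpart of $\Gamma_S(C;E)$. This is natural for maps which descend. The source is $n$-connective.

The scheme $S_r$ is totally complex and its fraction field has one prime above $\ell$. So it has $\ell$-cohomological dimension at most $2$ and no $\ell$-torsion in its Brauer group. Its motivic and \'etale cohomology therefore agree in positive weights. Hence the map from $\Gamma_S(C;E)$ to its \'etale counterpart has cofiber in degrees $<n$.

Consider the quiver whose vertices are the cells of $P_0$ and $P_1$, and whose arrows are the summands of the components of $P_1\to P_0$. Its arrows do not increase $n$. So inflation lifts to a map of diagrams on this quiver. Summing and taking cofibers gives $s$.

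On layers mod $\ell$, the composite $gs$ is obtained by taking $\mu_{\ell-1}$-invariants in the isomorphism
\[\mathrm{coker}(\mathcal P_1/\ell\to\mathcal P_0/\ell)(0)[\tau]\cong(K^M_*(k_0)/\ell)[\tau].\]
So $gs$ is an equivalence, and $(g's)(gs)^{-1}$ is $\phi^*$ on layers mod $\ell$. The same holds after tensoring with $\Gm^{-w}$. Lemma \ref{lem:tower} now gives both theorems, with $M$ the completion of $M'$ over $\F_p$.
\end{proof}

\end{document}
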